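\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cdim}{\operatorname{Cdim}}

\begin{document}

\title[A bi-Lipschitz Riemann mapping theorem]{A bi-Lipschitz Riemann mapping theorem for domains of finite type in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smoothly bounded pseudoconvex domains of finite type in $\C^2$ are quasi-isometric to the unit ball in the Kobayashi metric. This happens exactly when the boundary is a $3$-sphere and no blow-up of the Levi form vanishes along a curve. In that case the domain is even bi-Lipschitz diffeomorphic to the ball. For boundaries of arbitrary topology, the same condition on the Levi form characterizes the domains that are quasi-isometric to strongly pseudoconvex ones.

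When the condition fails, the conformal dimension of the Gromov boundary is at least five. As an application, convex domains with real-analytic boundary fall into infinitely many quasi-isometry classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subsetneq\C$ be simply connected. The Riemann map is an isometry between the hyperbolic metrics of $\Omega$ and of the disc, so all such domains have the same intrinsic geometry. In two variables there is no Riemann map, and one compares the Kobayashi distances $K_\Omega$ up to rough quasi-isometry instead.

The large-scale geometry of $K_\Omega$ has been studied through Gromov hyperbolicity. It was established by Balogh and Bonk \cite{BB} for strongly pseudoconvex domains, by Zimmer \cite{Zim} for convex domains of finite type, and by Fiacchi \cite{Fia} for all domains of finite type in $\C^2$; see also \cite{LiPW}. By an example of Edigarian \cite{Edi}, the last result does not extend to $\C^3$. Liu, Wang and Zhou \cite{LWZ} used Gehring--Hayman type inequalities to describe the boundary behaviour of quasi-isometries between strongly pseudoconvex domains and Gromov hyperbolic convex domains. Liu, Pu and Wang then obtained the following.

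\begin{thm}[\cite{LPW}]\label{known}
A homeomorphic rough quasi-isometry between two smoothly bounded pseudoconvex domains of finite type in $\C^2$ extends to the closures, and its boundary map is bi-H\"older.
\end{thm}

These results leave open when a quasi-isometry exists. Strongly pseudoconvex domains with contactomorphic boundaries are quasi-isometric, by the distance formula of \cite{BB}. At a weakly pseudoconvex point, however, the complex tangent bundle is not a contact structure, and the boundary is not locally modelled on the Heisenberg group. Could all convex domains of finite type still be quasi-isometric to the ball? We show that they are not, and we identify the only obstruction.

Throughout, $\Omega\subset\C^2$ is a bounded pseudoconvex domain of finite type with $C^\infty$ boundary. Let $X_1,X_2=JX_1$ be an orthonormal frame of the complex tangent bundle, and let $\lambda\ge0$ be the Levi form in this frame. For $p\in\partial\Omega$ and small $z=x+iy$ put
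\[
\lambda_p(z)=\lambda\big(\exp(xX_1+yX_2)p\big),\qquad S(p,r)=\max_{|z|\le r}\lambda_p(z).
\]

\begin{defn}
The domain $\Omega$ satisfies the \emph{circle condition} if there are $c,r_0>0$ with the following property. For every $p\in\partial\Omega$ and $0<r\le r_0$ there is $a\in[r/2,r]$ such that $\lambda_p\ge c\,S(p,r)$ on the circle $|z|=a$.
\end{defn}

Equivalently, no limit of rescalings of the functions $\lambda_p$ vanishes along a curve (Lemma \ref{blow}). Our first result is a coarse form of the Riemann mapping theorem.

\begin{thm}\label{ball}
The following are equivalent.
\begin{enumerate}
\item[(a)] $(\Omega,K_\Omega)$ is roughly quasi-isometric to the unit ball $\mathbb B^2$.
\item[(b)] There is a diffeomorphism $\Omega\to\mathbb B^2$ which is bi-Lipschitz for the Kobayashi metrics.
\item[(c)] $\partial\Omega$ is homeomorphic to $S^3$ and $\Omega$ satisfies the circle condition.
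\end{enumerate}
\end{thm}

It follows from a result that makes no topological assumption. We write $\Cdim\partial\Omega$ for the conformal Assouad dimension of the Gromov boundary; see Section \ref{cd}.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(a)] $(\Omega,K_\Omega)$ is roughly quasi-isometric to a smoothly bounded strongly pseudoconvex domain in $\C^2$.
\item[(b)] There is a diffeomorphism of $\Omega$ onto such a domain which is bi-Lipschitz for the Kobayashi metrics.
\item[(c)] $\Cdim\partial\Omega<5$.
\item[(d)] $\Omega$ satisfies the circle condition.
\end{enumerate}
\end{thm}

By Catlin's estimates \cite{Cat}, both theorems also hold for the Bergman metric and for the integrated Carath\'eodory metric. The dividing line does not follow the type of the boundary. Consider the convex domains
\[
E_k=\{|z_1|^2+|z_2|^{2k}<1\},\qquad
D_{k,l}=\{|z_1|^2+(\re z_2)^{2k}+(\im z_2)^{2l}<1\},
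\]
where $2\le k\le l$. They all have type $2k$ and the same circle of weakly pseudoconvex points.

\begin{cor}\label{examples}
The domains $E_k$ and $D_{k,k}$ are bi-Lipschitz diffeomorphic to the ball. If $l>k$, then
\[
2k+1\le\Cdim\partial D_{k,l}\le 2k+2 .
\]
In particular, no two of $\mathbb B^2,D_{2,3},D_{3,4},\dots$ are roughly quasi-isometric.
\end{cor}

The main work is the implication (d)$\Rightarrow$(b) of Theorem \ref{main}. We approximate the complex tangent bundle by a sequence of contact structures and connect consecutive ones by the flows in Gray's stability theorem. Each flow has bounded distortion, but infinitely many of them have to be composed. We centre the perturbations at minima of the Levi form, and show that along any trajectory the distortion is then concentrated at boundedly many scales.

Several ideas come from earlier work. Perturbing a confoliation to a contact structure goes back to Altschuler \cite{Alt} and Eliashberg--Thurston \cite{ET}. Quasiconformal contact flows were studied by Kor\'anyi and Reimann \cite{KR}. The circle condition is reminiscent of the strong $A_\infty$ condition of David and Semmes \cite{DS}, and bi-Lipschitz parametrizations of weighted Euclidean spaces were constructed in \cite{BL,BHS}. Our lower bound for the conformal dimension uses Pansu's length--volume method \cite{Pan}; see also \cite{MT}.

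\begin{rmk}
We treat dimension two only. We do not decide whether quasi-isometric strongly pseudoconvex domains must have contactomorphic boundaries, and we do not classify the domains that fail the circle condition.
\end{rmk}

Section 2 collects facts about the boundary and the Kobayashi metric. The contact structures and their flows are constructed in Section 3, and the bi-Lipschitz map in Section 4. Section 5 contains the estimates for the conformal dimension. The results stated above are deduced in Section 6.

\section{Preliminaries}

\subsection{Notation}\

(1) We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants never depend on the points or scales under consideration. All radii are smaller than a fixed small number.

(2) Put $M=\partial\Omega$. The complex tangent bundle of a hypersurface in $\C^2$ is trivial, so the frame $X_1,X_2$ exists globally. Let $T$ be a unit tangent field orthogonal to it, and let $\omega_1,\omega_2,\theta$ be the dual coframe. The sign of $T$ is chosen so that $\lambda=d\theta(X_1,X_2)\ge0$. Put
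\[
\omega=\omega_1+i\omega_2,\qquad Z=\tfrac12(X_1-iX_2).
\]

(3) The \emph{coordinates centred at} $p\in M$ are given by
\[
(z,t)\mapsto\exp(tT)\exp(xX_1+yX_2)p .
\]
We write $z^p$ for $z$ when the centre matters, and put $Q(p;r,v)=\{|z|<r,\ |t|<v\}$.

(4) $W(p;r,v)$ is the set of endpoints of paths in $M$ that start at $p$ and satisfy $\int|\omega|\le r$ and $\int|\theta|\le v$. The Carnot--Carath\'eodory distance defined by $X_1,X_2$ is denoted by $d$, and its balls by $B(p,r)$.

(5) A \emph{rough quasi-isometry} is a map which is bi-Lipschitz up to an additive constant and whose image is within bounded distance of every point.

\subsection{The boundary of a domain of finite type}\

Let $m$ be the maximal type of $M$, and put $\nu=\max\{m-2,1\}$. Expand
\[
\lambda_p=P_0+\dots+P_\nu+O(|z|^{\nu+1})
\]
into homogeneous polynomials. Finite type gives $\sum_j\|P_j\|\gtrsim1$; see \cite{NSW,Cat}. Therefore
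\begin{equation}\label{poly}
S(p,r)\asymp\sum_{j=0}^\nu\|P_j\|r^j\gtrsim r^\nu .
\end{equation}
It follows that, for $L\ge1$,
\begin{equation}\label{growth}
\begin{aligned}
&S(p,Lr)\lesssim L^{m-2}S(p,r),\\
&S(p,Lr)\gtrsim L\,S(p,r)\quad\text{if }\lambda(p)\le S(p,r)/2 .
\end{aligned}
\end{equation}
Since $\lambda\ge0$ is smooth, we also have $|\nabla\lambda|\lesssim\sqrt\lambda$.

\begin{lemma}\label{coord}
{\rm(a)} If $v\ge r^2S(p,r)$, then $Q(p;r,v)\subset W(p;r,v)\subset Q(p;2r,Cv)$.

{\rm(b)} Suppose that $S(p,r)\lesssim\sigma$ and $r^2\sigma\lesssim v\lesssim\min\{\sigma,r^2\}$. For any fixed $C$, the following hold on $W(p;Cr,Cv)$:
\begin{gather*}
Tz=0,\qquad Zz=1+O(r),\qquad \bar Zz=O(r),\qquad |X_it|+|X_iX_jt|\lesssim\sigma,\\
\lambda=\lambda_p(z)+O(r\sigma),\qquad |X_i\lambda|\lesssim\sigma/r .
\end{gather*}

{\rm(c)} Under the same assumptions, let $q\in W(p;Cr,Cv)$. Then $z^q=z^p-z^p(q)+O(r^2)$ on this set, and
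\[
\lambda_q(z)=\lambda_p(z^p(q)+z)+O(r\sigma)\qquad(|z|\lesssim r).
\]
In particular, $S(q,r)+r\sigma\asymp S(p,r)+r\sigma$.
\end{lemma}

\begin{proof}
We have $T=\partial_t$, and $X_1,X_2$ agree with $\partial_x,\partial_y$ at the origin. Write $z=\rho e^{i\phi}$. On $\{t=0\}$ the radial field is annihilated by $\theta$. Hence
\[
\partial_\rho\big(\theta(\partial_\phi)\big)=d\theta(\partial_\rho,\partial_\phi)=O\big(\rho\lambda+|\theta(\partial_\phi)|\big),
\]
so that $\theta(\partial_\phi)=O(\rho^2S(p,\rho))$ there. Consequently
\[
X_it=O\big(|z|S(p,|z|)+|t|\big).
\]
Gronwall's lemma gives the second inclusion in (a). For the first, follow a radius and then a line of $T$.

Suppose a function with bounded derivatives of all orders is $O(b)$ on a disc of radius $r$, where $b\gtrsim r^{\nu+1}$. By Taylor's formula its gradient is $O(b/r)$. Apply this to $\lambda_p$ and to $X_it(\cdot,0)$. Moreover, moving by $O(v)$ in the direction $T$ changes $\lambda$ by $O(\sqrt\sigma\,v+v^2)=O(r\sigma)$. This proves (b).

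Along a path with $\int|\omega|\lesssim r$, the increments of $z^p$ and of $z^q$ both equal $\int\omega+O(r^2)$. Together with (b), this gives (c).
\end{proof}

The ball-box theorem of Nagel, Stein and Wainger \cite{NSW} complements (a):
\begin{equation}\label{nsw}
W\big(p;r,r^2S(p,r)\big)\subset B(p,Cr).
\end{equation}
In particular, $B(p,r)$ has volume $\asymp r^4S(p,r)$.

\subsection{The Kobayashi metric}\

Identify a collar of $M$ in $\Omega$ with $M\times(0,\delta_0)$, using the nearest boundary point $p$ and the distance $\delta$ to the boundary. Define $R_\delta(p)$ by $R_\delta^2\,S(p,R_\delta)=\delta$. Catlin \cite{Cat} proved that the infinitesimal Kobayashi, Carath\'eodory and Bergman metrics are all comparable to
\begin{equation}\label{catlin}
\mathcal N(V)=\frac{|d\delta(V)|+|\theta(V)|}{\delta}+\frac{|\omega(V)|}{R_\delta(p)} .
\end{equation}
For a strongly pseudoconvex domain, $R_\delta\asymp\sqrt\delta$.

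\subsection{Conformal dimension}\label{cd}\

We define $\Cdim\partial\Omega$ as the infimum of the Assouad dimensions of all metrics on $M$ that are quasisymmetrically equivalent to $d$; see \cite{MT}. The next lemma is essentially contained in \cite{Fia,LiPW}. We recall the argument.

\begin{lemma}\label{qs}
The Gromov boundary of $(\Omega,K_\Omega)$ is quasisymmetric to $(M,d)$. A rough quasi-isometry between two domains of finite type in $\C^2$ induces a quasisymmetric homeomorphism of their boundaries. Thus $\Cdim\partial\Omega$ is a quasi-isometry invariant.
\end{lemma}

\begin{proof}
Put $\varrho(p,q)=d(p,q)^2S(p,d(p,q))$. By \eqref{growth} and Lemma \ref{coord}, this is comparable to a quasi-metric. So $\varrho^b$ is comparable to a metric $\varrho_b$ for some $b>0$ \cite[Proposition 14.5]{Hei}. By \eqref{growth}, $\varrho_b$ is quasisymmetrically equivalent to $d$. The hyperbolic cone over $(M,\varrho_b)$ is the collar with the distance
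\[
2\log\frac{\varrho_b(p,q)+\max\{\delta,\delta'\}^b}{(\delta\delta')^{b/2}} .
\]
A path of small $\mathcal N$-length starting at $(p,\delta)$ changes $\delta$ by a bounded factor and projects into $W(p;R_\delta(p),\delta)$. By \eqref{nsw} its endpoints are at bounded cone distance. Subdividing paths, we see that the cone distance is $\lesssim K_\Omega+1$.

For the converse, go up to height $\max\{\delta,\delta',\varrho(p,q)\}$, or to the top of the collar if that is lower. Then cross along a horizontal path and go down. Hence $\Omega$ is roughly quasi-isometric to the cone, and the assertions follow from \cite[Sections 6--8]{BS}.
\end{proof}

\section{Contact approximations of the boundary}

In this section and the next, $\Omega$ satisfies the circle condition.

\subsection{Tubes}\

Let $s>0$ be small and suppose $\lambda(p)\le s$. Let $r_p$ be the least radius with $S(p,r_p)=2s$. Then
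\[
\sqrt s\lesssim r_p\lesssim s^{1/\nu},
\]
so Lemma \ref{coord} applies with $r=r_p$ and $\sigma=v=s$.

Use the circle condition at the radius $Lr_p$, where $L$ is a large constant. By \eqref{growth} and the gradient bound for $\lambda_p$, we find a constant $c_0\in(0,1)$ and a radius $r_p\le a_p\lesssim r_p$ such that
\begin{equation}\label{annulus}
\lambda_p\ge4s\qquad\text{on}\quad a_p\le|z|\le(1+c_0)a_p .
\end{equation}
Let $z_p$ be a point where $\lambda_p$ attains its minimum over $|z|\le a_p$. We call $Q(p;2a_p,2s)$ the \emph{tube}, and $Q(p;4a_p,4s)$ the \emph{doubled tube}, of \emph{radius} $r_p$. Put
\[
\chi_p=\chi'(|z|/a_p)\,\chi''(t/s).
\]
Here $\chi',\chi''$ are fixed cut-off functions with values in $[0,1]$. The first equals $1$ on $[0,1]$ and is supported in $[0,1+c_0)$. The second equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. By \eqref{annulus}, the factor $\chi'(|z|/a_p)$ is locally constant at the points of the tube where $\lambda\le2s$.

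\begin{lemma}\label{tubes}
{\rm(a)} If $w$ lies in a doubled tube of radius $r$, then $S(w,r)\asymp s$ and $S(w,Lr)\gtrsim Ls$ for $L\ge1$. In particular, $S(w,R)\lesssim s$ implies $R\lesssim r$, and doubled tubes that meet have comparable radii.

{\rm(b)} There is a finite set $\mathcal P(s)\subset\{\lambda\le s\}$ such that the boxes $Q(p;r_p,s)$, $p\in\mathcal P(s)$, cover $\{\lambda\le s\}$. No point lies in more than $N_0$ of the corresponding doubled tubes, and $\lambda\le C_0s$ on them. The constants $N_0,C_0$ do not depend on $s$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{coord}(c) at the radius $Lr_p$, with $\sigma=S(p,Lr_p)$ and $v=s+(Lr_p)^2\sigma$. It gives $S(w,Lr_p)\asymp S(p,Lr_p)$, so (a) follows from \eqref{growth}.

For (b), fix a small $c>0$ and take a maximal set of points of $\{\lambda\le s\}$ for which the sets $W(p;cr_p,cs)$ are disjoint. By maximality and (a), every point of $\{\lambda\le s\}$ lies in some
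\[
W(p;Ccr_p,2cs)\subset Q(p;r_p,s).
\]
The disjoint sets have volume $\asymp r_p^2s$. Finiteness and bounded overlap follow from this and (a).
\end{proof}

Fix $A\ge\max\{N_0,C_0,2\}$ and put $s_k=A^{-k}s_0$. The small number $s_0$ is chosen last, and the constants in this section do not depend on it. The tubes with centres in $\mathcal P(s_k)$ are said to have \emph{level} $k$. Doubled tubes of level greater than $k$ lie in $\{\lambda\le s_k\}$. Tubes of consecutive levels that meet have comparable radii, by Lemma \ref{tubes}(a).

\subsection{The contact forms and their flows}\

Let $\kappa>0$ be a small constant. Define complex-valued functions on $M$ by
\[
h_k=\kappa s_k\sum_{p\in\mathcal P(s_k)}\chi_p\,(z^p-z_p),\qquad
h_\tau=(k+1-\tau)h_k+(\tau-k)h_{k+1},
\]
where $k\le\tau\le k+1$. We call this time interval \emph{step} $k$, and a dot denotes $\partial/\partial\tau$. During step $k$, $h_\tau$ is supported in the tubes of level $k$. On such a tube, of radius $r$, Lemma \ref{coord}(b) gives
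\begin{equation}\label{hbound}
|X_IT^jh_\tau|+|X_IT^j\dot h_\tau|\lesssim s_k^{1-j}r^{1-|I|}\qquad(|I|+j\le2).
\end{equation}
Here $X_I$ is a product of $|I|$ of the fields $X_1,X_2$. Put
\begin{gather*}
\beta_\tau=\im(\bar h_\tau\omega),\qquad\theta_\tau=\theta+\beta_\tau,\\
X_i^\tau=X_i-\beta_\tau(X_i)T,\qquad\lambda_\tau=d\theta_\tau(X_1^\tau,X_2^\tau).
\end{gather*}
The fields $X_1^\tau,X_2^\tau$ span $\ker\theta_\tau$. We write $Z^\tau=\frac12(X_1^\tau-iX_2^\tau)$.

\begin{lemma}\label{contact}
If $\kappa$ and $s_0$ are small, then $\lambda_\tau\asymp\lambda+s_k$ during step $k$. In particular, each $\theta_\tau$ is a contact form. On a tube of level $k$ and radius $r$,
\[
|X_i^\tau\lambda_\tau|\lesssim s_k/r,\qquad|T\lambda_\tau|\lesssim1 .
\]
\end{lemma}

\begin{proof}
Computing $d\theta_\tau$ gives
\[
\lambda_\tau=\lambda+2\re Zh_\tau+E .
\]
Here $E$ is a finite sum of terms with smooth coefficients, each containing a factor $h_\tau$ or $\bar h_\tau$ and at most one factor $Th_\tau$ or $T\bar h_\tau$. So $E=O(s_kr)$ by \eqref{hbound}.

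We have $|Zh_j|\le C_1\kappa s_j$ everywhere. On $\{\lambda\le s_j\}$ the factors $\chi'$ are locally constant, and therefore
\[
2\re Zh_j=\kappa s_j\Big(2\sum_p\chi_p+O(r)\Big)\ge\kappa s_j .
\]
For small $\kappa$ it follows that
\begin{equation}\label{positive}
\lambda+2\re Zh_j\ge\lambda/2+\kappa s_j\qquad\text{on }M .
\end{equation}
Take a convex combination of the cases $j=k$ and $j=k+1$. The error $E$ is absorbed when $s_0$ is small. The derivative bounds follow from \eqref{hbound} and Lemma \ref{coord}(b).
\end{proof}

Let $Y=Y_\tau$ be the vector field in $\ker\theta_\tau$ with
\[
\eta:=\omega(Y)=-\dot h_\tau/\lambda_\tau .
\]
Then $\iota_Yd\theta_\tau+\dot\theta_\tau$ vanishes on $\ker\theta_\tau$. Thus $Y$ is the vector field of Gray's theorem \cite[Theorem 2.2.2]{Gei}, and its flow carries $\ker\theta_0$ to $\ker\theta_\tau$. During step $k$, on a tube of level $k$ and radius $r$,
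\begin{equation}\label{Ybound}
|\eta|\lesssim r,\qquad|\theta(Y)|\lesssim s_kr^2,\qquad|X_i^\tau\eta|\lesssim1,\qquad|T\eta|\lesssim r/s_k .
\end{equation}
During this step a trajectory either is stationary or stays in the union of the tubes of level $k$.

Where $\lambda\le s_{k+1}$, the factors $\chi'$ of both levels are locally constant. There $|\bar Z^\tau\dot h_\tau|\lesssim s_kr$, and so
\begin{equation}\label{strain}
|\bar Z^\tau\eta|\lesssim r+|\eta|/r\qquad\text{on }\{\lambda\le s_{k+1}\}.
\end{equation}

\begin{lemma}\label{displace}
There is $\varepsilon_0>0$ with the following property. Let $\sigma=S(p,R)$ and $W=W(p;R,R^2\sigma)$, and suppose that $s_k\le\varepsilon_0\sigma$. Then every doubled tube of level $j\ge k$ that meets $W$ has radius $\lesssim R(s_j/\sigma)^{1/\nu}$. A trajectory which passes through $p$ at some time $\tau\ge k$ lies in $W$ at all times $\tau\ge k$. This remains true if $Y$ is multiplied by a function with values in $[0,1]$.
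\end{lemma}

\begin{proof}
Let $w\in W$ lie in such a tube, of radius $r$. Then $S(w,R)\asymp\sigma$ and $S(w,r)\asymp s_j$. If $\varepsilon_0$ is small this forces $r\le R$, and \eqref{growth} gives $\sigma\lesssim(R/r)^\nu s_j$.

Now sum \eqref{Ybound} over the steps $j\ge k$. As long as the trajectory remains in $W$, we get $\int|\omega|\lesssim\varepsilon_0^{1/\nu}R$ and $\int|\theta|\lesssim\varepsilon_0R^2\sigma$. So it cannot leave $W$ when $\varepsilon_0$ is small.
\end{proof}

\subsection{The total distortion}\

The bound \eqref{Ybound} allows a fixed amount of distortion in every step. The next proposition shows that these amounts do not accumulate.

\begin{proposition}\label{key}
Along every trajectory of $Y$,
\[
\int_0^\infty\big(|\eta|+|\bar Z^\tau\eta|\big)\,d\tau\lesssim1 .
\]
\end{proposition}

\begin{proof}
Since $|\eta|\lesssim s_k^{1/\nu}$ during step $k$, only the second term matters. It suffices to give a uniform bound on each finite union of steps $0,\dots,n$. Let $k_*\le n$ be the last step $k$ in which the trajectory meets a tube of level $k$. Let $q$ be its position at time $k_*+1$. Then $\lambda(q)\le C_0s_{k_*}$. We use coordinates centred at $q$ and follow the trajectory backwards in time.

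\smallskip
\textbf{Step 1: the scales at $q$.}
For $k\le k_*$ choose $\rho_k$ with $S(q,\rho_k)=2C_0s_k$. By \eqref{growth},
\begin{equation}\label{lacunary}
\rho_j\lesssim A^{-(j-k)/\nu}\rho_k\qquad(k\le j\le k_*).
\end{equation}
Apply Lemma \ref{displace} with $R=L\rho_k$ and a large constant $L$. It shows that during step $k$ the trajectory lies in $W(q;L\rho_k,Cs_k\rho_k^2)$. By the same lemma and Lemma \ref{tubes}(a), every tube of level $k$ or $k+1$ that it meets during this step has radius $\asymp\rho_k$.

Let $P_0,\dots,P_\nu$ be the homogeneous parts of $\lambda_q$. The largest of the numbers $\|P_j\|\rho_k^j/s_k$ is comparable to $1$. Let $\epsilon_k$ be the second largest of them, plus $\rho_k$. The ratio of two of these numbers, if both are nonzero, is a nonzero integer power of $\rho_k$ times a factor independent of $k$. By \eqref{lacunary}, every dyadic interval contains boundedly many $\rho_k$. Summing geometric series, one for each pair of indices, we obtain
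\begin{equation}\label{summable}
\sum_{k\le k_*}\epsilon_k^{1/\nu}\lesssim1 .
\end{equation}

Suppose that $\epsilon_k$ is smaller than a suitable constant $\epsilon_*$. Since $\lambda(q)\le S(q,\rho_k)/2$, the largest number then belongs to some $P=P_j$ with $j\ge1$. For any fixed $C$,
\begin{equation}\label{homog}
\lambda=P(z)+O(\epsilon_ks_k)\qquad\text{on }W(q;C\rho_k,Cs_k).
\end{equation}
The circle condition at the radius $\rho_k$ shows that $P\gtrsim s_k$ on a circle of comparable radius. By homogeneity,
\begin{equation}\label{definite}
P(z)\gtrsim s_k(|z|/\rho_k)^j\qquad\text{for all }z .
\end{equation}

\smallskip
\textbf{Step 2: the direction of the flow.}
Continue to assume that $\epsilon_k\le\epsilon_*$. Consider a tube met by the trajectory during step $k$, with centre $p\in\mathcal P(s)$, where $s=s_k$ or $s=s_{k+1}$. We claim that on this tube
\begin{equation}\label{centre}
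z^p-z_p=z+O(\epsilon_k^{1/\nu}\rho_k).
\end{equation}

Join $p$ to $q$ by moving along $T$ to $\{t=0\}$ and then radially. The polynomial $P$ increases along rays. By \eqref{homog}, on this path we therefore have
\[
\lambda\le\lambda(p)+O(\epsilon_ks_k)\le2s .
\]
In view of \eqref{annulus} and Lemma \ref{coord}(b), the function $|z^p|$ cannot reach $a_p$ on the path. Hence $|z^p(q)|<a_p$.

Let $p^*$ be the point whose coordinates centred at $p$ are $(z_p,0)$. By the minimality of $z_p$,
\[
\lambda(p^*)\le\lambda_p(z^p(q))=\lambda(q)+O(\rho_ks_k)\lesssim\epsilon_ks_k .
\]
Now \eqref{homog} and \eqref{definite} give $|z(p^*)|\lesssim\epsilon_k^{1/\nu}\rho_k$. Lemma \ref{coord}(c) yields \eqref{centre}.

It follows that on the trajectory
\[
h_k-h_{k+1}=\kappa\Big(s_k\sum_{p\in\mathcal P(s_k)}\chi_p-s_{k+1}\sum_{p\in\mathcal P(s_{k+1})}\chi_p\Big)z+O(\epsilon_k^{1/\nu}s_k\rho_k).
\]
The bracket is nonnegative. Indeed, wherever the second sum is nonzero, the first is at least $1$, while the second is at most $N_0\le A$. Thus
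\begin{equation}\label{radial}
\eta=c\,z+O(\epsilon_k^{1/\nu}\rho_k),\qquad0\le c\lesssim1,
\end{equation}
where $c$ depends on the time.

\smallskip
\textbf{Step 3: summation.}
Along the trajectory, $\dot z=\eta+O(\rho_k^2)$. If $\epsilon_k\le\epsilon_*$, then \eqref{radial} shows that, in backward time, $|z|$ increases by at most $C\epsilon_k^{1/\nu}\rho_k$ during step $k$. If $\epsilon_k>\epsilon_*$, the same bound holds because $|z|\lesssim\rho_k$.

Let $b_k$ be the maximum of $|z|/\rho_k$ during step $k$. By \eqref{lacunary} and \eqref{summable},
\[
\sum_{k\le k_*}b_k\lesssim\sum_{k\le k_*}\ \sum_{j=k}^{k_*}\epsilon_j^{1/\nu}\frac{\rho_j}{\rho_k}\lesssim1 .
\]
If $\epsilon_k$ and $b_k$ are both below a small constant, then \eqref{homog} gives $\lambda\le s_{k+1}$ on the trajectory during step $k$. In that case \eqref{strain} and \eqref{radial} give
\[
|\bar Z^\tau\eta|\lesssim b_k+\epsilon_k^{1/\nu}.
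\]
Otherwise this inequality follows from \eqref{Ybound}. Summing over $k$ completes the proof.
\end{proof}

\begin{cor}\label{transport}
Let $V$ be a tangent vector transported by the flow of $Y$, and put $u=\omega(V)$ and $e=\theta_\tau(V)$. For any two times $\tau_1,\tau_2$,
\begin{gather*}
|e(\tau_2)|\asymp|e(\tau_1)|,\\
(\lambda_\tau^{1/2}|u|)(\tau_2)\lesssim(\lambda_\tau^{1/2}|u|)(\tau_1)+|e(\tau_1)|\sum_j\frac{r_j}{\sqrt{s_j}} .
\end{gather*}
The sum is over the steps $j$ between $\tau_1$ and $\tau_2$. Here $r_j$ is the largest radius of a tube of level $j$ met during step $j$, and $r_j=0$ if there is none.
\end{cor}

\begin{proof}
We have $\mathcal L_Y\theta_\tau+\dot\theta_\tau=\gamma\theta_\tau$, where $\gamma=d\theta_\tau(Y,T)=O(|\eta|)$. Hence $\dot e=\gamma e$, which gives the first assertion. Next, Cartan's formula gives
\[
\dot u=(Z^\tau\eta)u+(\bar Z^\tau\eta)\bar u+(T\eta)e+d\omega(Y,V),
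\]
and the last term is $O\big(|\eta|(|u|+|e|)\big)$.

For $e=0$ this is a real-linear equation in the plane. The ratio of the singular values of its solution operator is at most
\[
\exp\Big(C\int(|\bar Z^\tau\eta|+|\eta|)\,d\tau\Big),
\]
which is bounded by Proposition \ref{key}. The area form $\lambda_\tau\,\omega_1\wedge\omega_2$ on $\ker\theta_\tau$ is the restriction of $d\theta_\tau$, so the flow multiplies it by the bounded factor $\exp\int\gamma$. Therefore $\lambda_\tau^{1/2}|u|$ is preserved up to a bounded factor when $e=0$.

The general case follows from Duhamel's formula. Indeed, during step $j$ we have $\lambda_\tau^{1/2}(|T\eta|+|\eta|)\lesssim r_j/\sqrt{s_j}$.
\end{proof}

\section{The bi-Lipschitz map}

We now fix $s_0$ and allow constants to depend on it. On the collar define the norms
\[
\mathcal N_k(V)=\frac{|d\delta(V)|+|\theta_k(V)|}{\delta}+\Big(\frac{\lambda_k}{\delta}\Big)^{1/2}|\omega(V)| .
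\]
Since $\lambda_0\asymp1$, the norm $\mathcal N_0$ has the form that \eqref{catlin} takes on a strongly pseudoconvex domain. We run the flow of $Y$ on each level set of $\delta$, and switch it off when the tubes become too small to be seen from that height.

\begin{proposition}\label{interior}
There is a diffeomorphism $F$ of $\Omega$ which preserves the collar and satisfies $\mathcal N(F_*V)\asymp\mathcal N_0(V)$ there.
\end{proposition}

\begin{proof}
For each tube choose a cut-off $\tilde\chi_p$ of the same product form as $\chi_p$, equal to $1$ on the tube and supported in the doubled tube. Put
\[
H_k=s_k\sum_{p\in\mathcal P(s_k)}r_p^2\,\tilde\chi_p,\qquad\zeta_k=\psi(H_k/\delta).
\]
Here $\psi$ is smooth with values in $[0,1]$, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. On a tube of level $k$ and radius $r$,
\begin{equation}\label{cutoff}
H_k\asymp s_kr^2,\qquad r|X_i\zeta_k|+s_k|T\zeta_k|+\delta|\partial_\delta\zeta_k|\lesssim1 .
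\end{equation}

On $M\times(0,\delta_0)$, follow the vector field $\zeta_kY_\tau$ during step $k$, for $k=0,1,2,\dots$. Since $\max H_k\to0$, only finitely many steps act on any compact set. Their composition is a diffeomorphism $F$ which preserves $\delta$. We may assume that $s_0$ was chosen so small that $H_k\le\delta_0/2$ for all $k$. Then $F$ extends by the identity to $\Omega$.

Fix a starting point, at height $\delta$. Let $k$ be the first step in which $H_k\le2\delta$ somewhere on its trajectory. Let $(p,\delta)$ be its position at time $k$. We estimate the derivative of $F$ in three parts.

\smallskip
\textbf{Part 1: the steps $j<k$.}
In these steps $\zeta_j=1$ near the trajectory, and $\delta\lesssim s_jr_j^2$ whenever $r_j\ne0$. Hence
\[
\frac1{\sqrt\delta}\sum_{j<k}\frac{r_j}{\sqrt{s_j}}\lesssim\frac1\delta\sum_{j<k}r_j^2\lesssim\frac1\delta .
\]
Apply Corollary \ref{transport} in both directions of time. It shows that the derivative of the flow up to time $k$ is uniformly bi-Lipschitz from $\mathcal N_0$ to $\mathcal N_k$.

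\smallskip
\textbf{Part 2: $\mathcal N_k\asymp\mathcal N$ at $(p,\delta)$.}
Suppose first that $p$ lies in a tube of level $k$ and radius $r$. By Lemmas \ref{tubes} and \ref{displace}, the rest of the trajectory projects into $W(p;Cr,Cs_kr^2)$, and the tubes of level $k$ meeting this set have radius $\asymp r$. During step $k$ the trajectory stays in such tubes, and $H_k\le2\delta$ at one of its points. Therefore
\begin{equation}\label{small}
s_kr^2\lesssim\delta .
\end{equation}

In all cases we claim that
\begin{equation}\label{match}
S(p,R_\delta(p))\asymp s_k .
\end{equation}
For $k=0$ the upper bound is clear. For $k\ge1$ we have $H_{k-1}(p)>2\delta$. So $p$ lies in a doubled tube of level $k-1$ whose radius $r'$ satisfies $\delta\lesssim s_kr'^2$. Since $S(p,r')\asymp s_k$, we get $R_\delta(p)\lesssim r'$, which gives the upper bound.

The lower bound is clear if $\lambda(p)\ge s_k$. Otherwise $p$ lies in a tube of level $k$, and \eqref{small} gives $R_\delta(p)\gtrsim r$. This proves \eqref{match}.

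In particular $\lambda(p)\lesssim s_k$, so that $(\lambda_k(p)/\delta)^{1/2}\asymp1/R_\delta(p)$. Finally, either $\theta_k=\theta$ at $p$, or \eqref{small} applies and
\[
\frac{|\theta_k(V)-\theta(V)|}{\delta}\lesssim\frac{s_kr}{\delta}|\omega(V)|\lesssim\Big(\frac{s_k}\delta\Big)^{1/2}|\omega(V)| .
\]
Thus $\mathcal N_k\asymp\mathcal N$ at $(p,\delta)$.

\smallskip
\textbf{Part 3: the steps $j\ge k$.}
If $p$ lies in no tube of level $k$, these steps fix a neighbourhood of $(p,\delta)$. Otherwise Lemma \ref{displace} and \eqref{small} give
\[
H_j\lesssim s_jr^2\lesssim(s_j/s_k)\,\delta
\]
on the trajectory. So only boundedly many steps act near it.

At any moment when one of them acts, we have $H_j\ge\delta$. Then $s_j\asymp s_k$, the local radius is $\asymp r$, and $\delta\asymp s_kr^2$. If there is such a moment, then $R_\delta\asymp r$ along the whole remaining trajectory.

Let $V$ be a transported vector, and now put $u=\omega(V)$ and $e=\theta(V)$. The component $d\delta(V)$ is constant. By Cartan's formula,
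\[
\dot u=V(\zeta_j\eta)+\zeta_j\,d\omega(Y,V),\qquad
\dot e=V\big(\zeta_j\theta(Y)\big)+\zeta_j\,d\theta(Y,V),
\]
where $\theta(Y)=-\im(\bar h_\tau\eta)$. Using \eqref{hbound}, \eqref{Ybound}, \eqref{cutoff} and $\lambda\lesssim s_k$, we obtain
\[
\frac{|\dot u|}{r}+\frac{|\dot e|}{\delta}\lesssim\frac{|u|}{r}+\frac{|e|+|d\delta(V)|}{\delta}.
\]
By Gronwall's lemma, these boundedly many steps change $\mathcal N(V)$ by a bounded factor. The three parts together prove the proposition.
\end{proof}

It remains to realize $\ker\theta_0$ as the boundary of a strongly pseudoconvex domain. Writing $w$ for the variable in $\C^2$, put
\[
\Omega_\varepsilon=\{w\in\Omega:\ \operatorname{dist}(w,M)\,e^{-|w|^2}>\varepsilon\}.
\]

\begin{thm}\label{construct}
If $\Omega$ satisfies the circle condition and $\varepsilon>0$ is small, then $\Omega_\varepsilon$ is strongly pseudoconvex, and there is a diffeomorphism $\Omega\to\Omega_\varepsilon$ which is bi-Lipschitz for the Kobayashi metrics.
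\end{thm}

\begin{proof}
By Oka's lemma, $-\log\operatorname{dist}(w,M)+|w|^2$ has complex Hessian at least the identity near $M$. So the Levi form of $\partial\Omega_\varepsilon$ is $\gtrsim\varepsilon$. Identify $\partial\Omega_\varepsilon$ with $M$ by normal projection. Its complex tangent bundle becomes $\ker\vartheta_\varepsilon$, for a smooth family of forms with $\vartheta_0=\theta$. Define $\Phi(\varepsilon,a)$ by
\[
(\vartheta_\varepsilon+a\beta_0)\wedge d(\vartheta_\varepsilon+a\beta_0)=\Phi(\varepsilon,a)\,\theta\wedge\omega_1\wedge\omega_2 .
\]
Then $\Phi(0,0)=\lambda$. The proof of Lemma \ref{contact}, in particular \eqref{positive}, gives $\Phi(0,a)\gtrsim a$ for $0<a\le1$. Also $\Phi(\varepsilon,0)\gtrsim\varepsilon$.

Hence both partial derivatives of $\Phi$ at $(0,0)$ are positive on the zero set of $\lambda$. By compactness, $\Phi(\varepsilon,a)>0$ for all small $\varepsilon,a\ge0$ that are not both zero. So $\vartheta_\varepsilon$ and $\theta_0$ are joined by a path of contact forms. Gray's theorem gives a contactomorphism from $(M,\ker\theta_0)$ onto $\partial\Omega_\varepsilon$ which is isotopic to the normal identification.

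Extend it to a diffeomorphism $G:\overline\Omega\to\overline{\Omega_\varepsilon}$ that has product form, in collar coordinates, near the boundary. By \eqref{catlin} for $\Omega_\varepsilon$, the pullback of its Kobayashi metric under $G$ is comparable to $\mathcal N_0$ near $M$. On compact sets all the metrics involved are comparable. So Proposition \ref{interior} shows that $G\circ F^{-1}$ is bi-Lipschitz for the infinitesimal Kobayashi metrics, and hence for the distances.
\end{proof}

\section{Conformal dimension of the boundary}

In this section the circle condition is not assumed. A \emph{blow-up} of $\lambda$ is a locally uniform limit of functions
\[
\lambda_{p_i}(r_iz)/S(p_i,r_i),\qquad r_i\to0 .
\]
By \eqref{poly}, every such sequence has a convergent subsequence. The limit is a nonzero, nonnegative polynomial of degree at most $m-2$.

Let $\mu(\Omega)$ be the largest number $2k+2$ such that $(\re e^{i\phi}z)^{2k}$ is a blow-up for some $\phi$. The constant $1$ is always a blow-up, so $2\le\mu(\Omega)\le m$.

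\begin{lemma}\label{blow}
The following are equivalent: the circle condition holds; every blow-up has finitely many zeros; $\mu(\Omega)=2$.
\end{lemma}

\begin{proof}
If the circle condition fails, some blow-up vanishes at a point of each circle $|z|=a$ with $1/2\le a\le1$. So it has infinitely many zeros.

The zero set of a blow-up $P$ with infinitely many zeros contains an analytic arc. Near a generic point $z_0$ of the arc, $P$ is a positive function times the $2k$-th power of a defining function of the arc, where $k\ge1$. By Lemma \ref{coord}(c), the normalized polynomials $P(z_0+\rho z)$ are again blow-ups. The set of blow-ups is closed. Letting $\rho\to0$, we conclude that $\mu(\Omega)\ge2k+2\ge4$.

Finally, if $\mu(\Omega)\ge4$, then some blow-up vanishes on a line through the origin. This contradicts the circle condition.
\end{proof}

\begin{thm}\label{dimension}
For every smoothly bounded pseudoconvex domain $\Omega\subset\C^2$ of finite type $m$,
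\[
\mu(\Omega)+1\le\Cdim\partial\Omega\le m+2 .
\]
\end{thm}

\begin{proof}
The volume of $B(p,r)$ is comparable to $r^4S(p,r)$. By \eqref{growth}, the Assouad dimension of $d$ is therefore at most $m+2$.

For the lower bound write $\mu=\mu(\Omega)=2k+2$, and let $(p_i,r_i)$ produce the blow-up $(\re e^{i\phi}z)^{2k}$. Fix an integer $n$. Take $i$ large, and abbreviate $p=p_i$, $r=r_i$, $\sigma=S(p,r)$. Consider the grid of points $w_{j,l}$ whose coordinates centred at $p$ are
\[
z=\sqrt{-1}\,e^{-i\phi}\,\frac{jr}{n},\qquad t=\frac{l\,r^2\sigma}{n^\mu},\qquad0\le j\le n,\quad1\le l\le n^\mu .
\]
We call the points with a given $l$ a \emph{row}. By Lemma \ref{coord}(c), for each fixed $\rho>0$ and each grid point $w$,
\begin{equation}\label{gridS}
S(w,\rho r)=\sigma\big(\rho^{2k}+o(1)\big)\qquad(i\to\infty).
\end{equation}
For large $i$ the grid has the following properties, with constants independent of $n$.
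\begin{enumerate}
\item Consecutive points of a row are at distance $\lesssim r/n$.
\item Distinct grid points are at distance $\gtrsim r/n$.
\item The grid has diameter $\lesssim r$, and the ends of each row are at distance $\gtrsim r$.
\end{enumerate}

To see (1), lift the radial segment between the two values of $z$ to a horizontal path starting at $w_{j,l}$. On radial directions $\theta-dt=O(|t|)$, so $t$ changes by $O(r^3\sigma)$ along the lift. By \eqref{nsw} and \eqref{gridS}, its endpoint is at distance $o(r)$ from $w_{j+1,l}$.

Property (2) is clear when the values of $j$ differ. Otherwise the two points differ by the flow of $T$ for a time at least $r^2\sigma n^{-\mu}$. By \eqref{gridS} and Lemma \ref{coord}(a), this exceeds the extent in $t$ of a ball of radius $cr/n$ when $c$ is small. Property (3) follows from \eqref{nsw}.

Now let $d'$ be a metric quasisymmetrically equivalent to $d$, and let $q>1$ exceed its Assouad dimension. Let $D$ be the $d'$-diameter of the grid, and put
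\[
\ell_{j,l}=d'(w_{j,l},w_{j+1,l})\qquad(j<n).
\]
By (1), (2) and quasisymmetry, the $d'$-balls about $w_{j,l}$ of radius $c\,\ell_{j,l}$ are disjoint for a constant $c>0$. Group them according to the dyadic size of their radii. Since $q$ exceeds the Assouad dimension, we get
\[
\sum_{j,l}\ell_{j,l}^{\,q}\lesssim D^q .
\]
On the other hand, (3) and quasisymmetry give $\sum_j\ell_{j,l}\gtrsim D$ for each row. H\"older's inequality yields
\[
\sum_{j,l}\ell_{j,l}^{\,q}\gtrsim n^\mu\,n^{1-q}D^q .
\]
Letting $n\to\infty$, we conclude that $q\ge\mu+1$.
\end{proof}

\section{Applications}

We can now deduce the results of the introduction.

\smallskip
\textbf{Proof of Theorem \ref{main}.}
The implication (b)$\Rightarrow$(a) is clear. A strongly pseudoconvex domain has $m=2$, so (a) gives $\Cdim\partial\Omega\le4$ by Lemma \ref{qs} and Theorem \ref{dimension}. Thus (a) implies (c).

If (c) holds, then $\mu(\Omega)<4$ by Theorem \ref{dimension}. Since $\mu(\Omega)$ is even, it equals $2$, and Lemma \ref{blow} gives (d). Finally, (d)$\Rightarrow$(b) is Theorem \ref{construct}.
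\qed

\smallskip
\textbf{Proof of Theorem \ref{ball}.}
Again (b) implies (a). Also (a) implies (c), by Lemma \ref{qs} and Theorem \ref{main}.

Assume (c). By Theorem \ref{construct} we may replace $\Omega$ by the strongly pseudoconvex domain $\Omega_\varepsilon$. Its boundary is homeomorphic, and hence diffeomorphic, to $S^3$. We use three classical results.
\begin{enumerate}
\item A holomorphically fillable contact structure on $S^3$ is tight, and so is contactomorphic to the standard one \cite{El1,El2}.
\item A Stein filling of the standard $S^3$ is diffeomorphic to the closed $4$-ball \cite{El1}.
\item Every diffeomorphism of $S^3$ extends to the closed $4$-ball \cite{Cerf}.
\end{enumerate}
They give a diffeomorphism $\overline{\Omega_\varepsilon}\to\overline{\mathbb B^2}$ whose boundary map is a contactomorphism. We may take it to have product form near the boundary. By \eqref{catlin} it is bi-Lipschitz for the Kobayashi metrics.
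\qed

\smallskip
\textbf{Proof of Corollary \ref{examples}.}
Each of the domains has the form $\{|z_1|^2+\varphi(z_2)<1\}$. It is convex, so its boundary is a sphere. Up to a smooth positive factor,
\[
\lambda=|z_1|^2\varphi_{z_2\bar z_2}+|\varphi_{z_2}|^2 .
\]
Hence $\lambda$ vanishes exactly on the circle $\Gamma=M\cap\{z_2=0\}$, which is transverse to the complex tangent bundle.

For $E_k$ and $D_{k,k}$ we have $\lambda\asymp\operatorname{dist}(\cdot,\Gamma)^{2k-2}$. If $p$ is near $\Gamma$, the surface $\{t=0\}$ through $p$ meets $\Gamma$ transversally at a single point $z_0$, and
\[
\lambda_p(z)\asymp|z-z_0|^{2k-2}.
\]
So every blow-up has at most one zero. Lemma \ref{blow} and Theorem \ref{ball} give the first assertion.

Let $l>k$ and $p\in\Gamma$. On the surface $\{t=0\}$ we have $z_2=e^{i\phi}z+O(|z|^2)$ for some $\phi$. Therefore
\[
\lambda_p(z)=c\,(\re e^{i\phi}z)^{2k-2}+O(|z|^{2k-1}),\qquad c>0 .
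\]
It follows that $\mu(D_{k,l})=m=2k$, and Theorem \ref{dimension} gives the stated bounds. The intervals $[2k+1,2k+2]$ with $k\ge2$ are disjoint, while $\Cdim\partial\mathbb B^2\le4$. The last assertion now follows from Lemma \ref{qs}.
\qed

\end{document}
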